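\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\e{\epsilon}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Lagrangian mean curvature flow for continuous potentials]
{Lagrangian mean curvature flow for entire continuous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification. Primary 53E10, 35K55, 35D40.}

\begin{abstract}
We prove that the potential equation of Lagrangian mean curvature flow makes every continuous initial function locally Lipschitz at once, in all dimensions and with no condition on convexity, phase or growth. For data of oscillation at most $a$, an a priori gradient bound holds exactly when $t>a/\pi$. The best bound does not depend on the dimension, and we find its asymptotics at this threshold. In dimension one we show that entire graphical curve shortening flows correspond bijectively to distributional derivatives of continuous functions.
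\end{abstract}

\maketitle

\section{introduction}

For a real symmetric $n\times n$ matrix $X$ with eigenvalues $\lambda_i$, let $\Theta(X)=\sum_{i=1}^n\arctan\lambda_i$. The mean curvature flow of the Lagrangian graphs $(x,Du(x,t))$ in $\C^n$ is described by the problem
\begin{equation}\label{flow}
\left\{
\begin{array}{l}
\dfrac{\partial u}{\partial t}=\Theta(D^2u),\\[6pt]
u(x,0)=u_0(x).
\end{array}
\right.
\end{equation}
Chen and Pang \cite{CP} showed that every continuous $u_0:\R^n\to\R$ gives a unique continuous viscosity solution for all $t\geq0$. Their theorem leaves open whether this solution has a gradient, and hence whether it describes a family of graphs at all. Our main result answers this question. We write
$$|Du|(x,t)=\limsup_{y\to x}\frac{|u(y,t)-u(x,t)|}{|y-x|}.$$

\begin{thm}\label{main}
Let $u_0:\R^n\to\R$ be continuous. Then the viscosity solution $u$ of \eqref{flow} is locally Lipschitz on $\R^n\times(0,\infty)$, and it satisfies the following estimates.
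\begin{enumerate}
\item[(i)] Let $0<\rho\leq\sqrt t$. Suppose $|u_0(y)-u_0(y')|\leq\pi t/2$ for all $y,y'\in\overline B_{8n\sqrt t}(x)$ with $|y-y'|\leq\rho$. Then
$$|Du|(x,t)\leq (n+1)\pi\,\frac t\rho .$$
\item[(ii)] Suppose that for some $a>0$ and $\Lambda\geq0$,
\begin{equation}\label{coarse}
|u_0(x)-u_0(y)|\leq a+\Lambda|x-y|\qquad\text{for all }x,y\in\R^n,
\end{equation}
and put $t_0=a/\pi$. Then for $0<\tau\leq t_0$ and $t\geq t_0+\tau$,
$$\sup_{x\in\R^n}|Du|(x,t)\leq\Lambda+2\sqrt{t_0\log\frac{2t_0}{\tau}}+\sqrt{2\tau}.$$
\end{enumerate}
\end{thm}

Smooth longtime solutions of \eqref{flow} are known under conditions on the initial Hessian, such as $-(1-\delta)I_n\leq D^2u_0\leq(1-\delta)I_n$ in \cite{CCH} and two-convexity in \cite{TTW}. Without such conditions the operator $\Theta$ is neither uniformly elliptic nor concave, and the phase $\Theta(D^2u)$ may take any value in $(-n\pi/2,n\pi/2)$.

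For the elliptic equation $\Theta(D^2u)=c$ with subcritical phase, the interior gradient estimate fails in general, by Fan, Li and Wang \cite{FLW}. The closest result to ours is that of Li and Wei \cite{LW}. They use a two-point function to prove an interior Lipschitz estimate for that equation in dimension three, below a sharp height threshold. Theorem \ref{main} needs no smallness and no restriction on the dimension or the phase.

\begin{rem}\label{r1}
The regularity statement is local: every continuous viscosity solution of $u_t=\Theta(D^2u)$ on an open subset of space-time is locally Lipschitz (see \S3). For $n\geq3$ this cannot be improved to $C^1$. Indeed, Mooney and Savin \cite{MS} constructed Lipschitz viscosity solutions $w$ of $\Theta(D^2w)=c$ which are not $C^1$, and $w+ct$ solves the parabolic equation.
\end{rem}

When $n=1$ the function $v=u_x$ solves the graphical curve shortening flow
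\begin{equation}\label{csf}
v_t=\frac{v_{xx}}{1+v_x^2},
\end{equation}
and $u$ measures the area under the graph of $v$. In this case the waiting time $a/\pi$ was discovered by Sobnack and Topping \cite{ST}, who call the phenomenon delayed regularity. Part (ii) of Theorem \ref{main} extends it to all dimensions. Solutions of \eqref{csf} have been constructed from $L^p_{\rm loc}$ data with $p>1$ in \cite{CK}, from $L^1$ data in \cite{ST}, and from Radon measures without atoms in \cite{S}. Part (i) allows us to determine all possible initial data.

\begin{thm}\label{trace}
Let $0<T\leq\infty$.
\begin{enumerate}
\item[(i)] Every smooth solution $v$ of \eqref{csf} on $\R\times(0,T)$ converges in the sense of distributions, as $t\to0$, to $u_0'$ for some continuous function $u_0$. This limit determines $v$.
\item[(ii)] For every continuous $u_0:\R\to\R$ the solution $u$ of \eqref{flow} is smooth for $t>0$, and $v=u_x$ solves \eqref{csf} with limit $u_0'$.
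\end{enumerate}
In particular, the nonnegative smooth solutions of \eqref{csf} on $\R\times(0,T)$ correspond bijectively to the nonnegative Radon measures on $\R$ without atoms.
\end{thm}

No growth condition is imposed here. Part (i) follows quickly from \cite{CP} after passing to the potential, while (ii) uses Theorem \ref{main}.

Our last theorem says that one-dimensional solutions are the worst case in every dimension, and that Theorem \ref{main} (ii) is sharp. For $a,t>0$ let $L_n(a,t)\in[0,\infty]$ be the supremum of $|Du|(x,t)$ over all $x\in\R^n$ and all solutions of \eqref{flow} with $u_0$ continuous and $\osc_{\R^n}u_0\leq a$.

\begin{thm}\label{sharp}
Let $n\geq1$.
\begin{enumerate}
\item[(i)] Let $u$ solve \eqref{flow} on $\R^n$, and let $\varphi$ solve \eqref{flow} on $\R$ with odd continuous initial data. If
\begin{equation}\label{modulus}
|u(x,t)-u(y,t)|\leq2\varphi\Big(\frac{|x-y|}2,t\Big)\qquad\text{for all }x,y\in\R^n
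\end{equation}
holds at $t=0$, then it holds for all $t>0$.
\item[(ii)] $L_n(a,t)=L_1(a,t)$. This number is finite if and only if $t>t_0=a/\pi$, and
$$\lim_{\tau\downarrow0}\frac{L_n(a,t_0+\tau)}{\sqrt{t_0\log(t_0/\tau)}}=2.$$
\end{enumerate}
\end{thm}

The proofs use doubling of variables, as in Ishii--Lions \cite{IL}, and \eqref{modulus} is modelled on the estimates of Andrews and Clutterbuck \cite{AC} for quasilinear equations. At a maximum of the doubled function one obtains two matrices $X\leq Y$, with $X$ negative and $Y$ positive in the direction joining the two points. The difficulty is to bound $\Theta(Y)-\Theta(X)$ from below when nothing controls the other entries, so that the linearized operator may be arbitrarily degenerate.

We deal with this by a rotation of coordinates. Rotations of Lagrangian graphs were used by Yuan \cite{Y} for the elliptic equation and in \cite{CCY} for the flow. Here we rotate by $\pi/2$ in a single complex line, the one through the two points. This is a partial Legendre transform, and a related phase shift appears in the minimum principle of Darvas and Rubinstein \cite{DR}. The rotation moves the phases of $X$ and $Y$ by $\pi/2$ in opposite directions, and the rotated matrices are still ordered up to an error of rank one. The resulting gap tends to $\pi$, which accounts for the time $a/\pi$.

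The paper is organized as follows. In \S2 we prove the matrix inequality and a two-point maximum principle. We prove Theorem \ref{main} in \S3, and Theorems \ref{trace} and \ref{sharp} in \S4.

\section{preliminaries}

By a \emph{solution} on a space-time cylinder we mean a continuous function which solves $u_t=\Theta(D^2u)$ in the viscosity sense \cite{CIL} in the interior. If $u$ is a solution, so is $-u$. Since $|\Theta|<n\pi/2$, every solution satisfies
\begin{equation}\label{time}
|u(x,t)-u(x,t')|\leq\frac{n\pi}2|t-t'|.
\end{equation}
To see this at an interior point $x_0$, compare $\pm u$ for $t\geq t'$ with the strict supersolution $\pm u(x_0,t')+\e+M|x-x_0|^2+\frac{n\pi}2(t-t')$, where $M$ is large, and let $\e\to0$.

We will use the following two known results.

\begin{thm}[\cite{CP}]\label{comparison}
If $u$ and $w$ are a continuous viscosity subsolution and supersolution on $\R^n\times[0,T)$, and $u\leq w$ at $t=0$, then $u\leq w$. For every continuous $u_0$, problem \eqref{flow} has a unique solution on $\R^n\times[0,\infty)$.
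\end{thm}

\begin{thm}[\cite{EH1,EH2,ES}]\label{curves}
Every $v_0\in C_c^\infty(\R)$ is the initial value of a smooth solution of \eqref{csf} on $\R\times[0,\infty)$. If a family of smooth solutions of \eqref{csf} is uniformly bounded on each compact subset of $\R\times(0,\infty)$, then so are its derivatives of every order.
\end{thm}

In the next three statements we write $X(\xi)=\xi^TX\xi$ and
$$X=\begin{pmatrix}\alpha&b^T\\ b&X'\end{pmatrix},\qquad \xi=(\xi_1,\xi')\in\R\times\R^{n-1}.$$
Recall that $\Theta(X)$ is a continuous choice of the argument of $\det(I+iX)$.

\begin{lem}\label{rankone}
For every unit vector $e$ and every $s\geq0$,
\begin{equation}\label{r}
0\leq\Theta(X+s\,e\otimes e)-\Theta(X)\leq2\arctan\frac s2 .
\end{equation}
Consequently $0\leq\Theta(X+P)-\Theta(X)\leq\tr P$ whenever $P\geq0$.
\end{lem}

\begin{proof}
We may take $e=e_1$. By the Schur complement formula,
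$$\det(I+iX)=(\zeta+i\alpha)\det(I+iX'),\qquad\zeta=1+b^T(I+iX')^{-1}b .$$
Here $\operatorname{Re}\zeta=1+b^T(I+X'^2)^{-1}b\geq1$. Hence
$$\Theta(X)=\Theta(X')+\arctan\frac{\alpha+\operatorname{Im}\zeta}{\operatorname{Re}\zeta},$$
because the two sides are continuous in $X$, agree modulo $2\pi$, and vanish at $X=0$. Adding $s\,e_1\otimes e_1$ changes only $\alpha$, and increases the argument of the arctangent by at most $s$. On an interval of length $s$ the arctangent increases by at most $2\arctan(s/2)\leq s$. This proves \eqref{r}. The last assertion follows by diagonalizing $P$.
\end{proof}

When $\alpha\neq0$ we define the rotated matrix
$$\widehat X=\begin{pmatrix}-1/\alpha&b^T/\alpha\\ b/\alpha&X'-bb^T/\alpha\end{pmatrix}.$$
A direct computation gives
\begin{equation}\label{legendre}
\widehat X(p,\xi')=X(\xi_1,\xi')-2p\,\xi_1\qquad\text{when }p=\alpha\xi_1+b\cdot\xi'.
\end{equation}

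\begin{lem}\label{rotation}
If $\alpha\neq0$, then $\Theta(\widehat X)=\Theta(X)-\frac\pi2\sgn\alpha$.
\end{lem}

\begin{proof}
The rotation $U(z_1,z')=(-iz_1,z')$ of $\C^n$ maps the graph of $X$ to the graph of $\widehat X$. Explicitly,
$$(I+i\widehat X)M=U(I+iX),\qquad\text{where }M\xi=(\alpha\xi_1+b\cdot\xi',\,\xi').$$
Taking determinants gives $\alpha\det(I+i\widehat X)=-i\det(I+iX)$. So the formula holds modulo $2\pi$. Both of its sides are continuous on the convex sets $\{\alpha>0\}$ and $\{\alpha<0\}$, and they agree at $X=\pm e_1\otimes e_1$.
\end{proof}

\begin{prop}\label{gap}
Let $e$ be a unit vector and $\gamma\in\R$. Suppose that the symmetric matrices $X,Y$ satisfy
\begin{equation}\label{pair}
X(\xi)-Y(\eta)\leq\gamma|\xi-\eta|^2\qquad\text{whenever }\xi-\eta\in\R e .
\end{equation}
Then $\Theta(X)-\Theta(Y)\leq2\arctan(2\gamma)$.
\end{prop}

\begin{proof}
Taking $\xi=\eta$ gives $X\leq Y$, which settles the case $\gamma\geq0$. Let $\gamma=-\beta<0$ and take $e=e_1$. The choices $(\xi,\eta)=(e_1,0)$ and $(0,e_1)$ give $X_{11}\leq-\beta$ and $Y_{11}\geq\beta$. By Lemma \ref{rotation},
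\begin{equation}\label{shift}
\Theta(X)-\Theta(Y)=\Theta(\widehat X)-\Theta(\widehat Y)-\pi .
\end{equation}
Given $(p,\xi')$, choose $\xi_1$ as in \eqref{legendre}, and choose $\eta_1$ in the same way for $Y$. With $h=\xi_1-\eta_1$, we obtain from \eqref{pair} that
$$\widehat X(p,\xi')-\widehat Y(p,\xi')=X(\xi_1,\xi')-Y(\eta_1,\xi')-2ph\leq-\beta h^2-2ph\leq\frac{p^2}\beta .$$
Thus $\widehat X\leq\widehat Y+\beta^{-1}e_1\otimes e_1$, and Lemma \ref{rankone} gives
$$\Theta(\widehat X)-\Theta(\widehat Y)\leq2\arctan\frac1{2\beta}=\pi-2\arctan(2\beta).$$
Together with \eqref{shift} this is the required inequality.
\end{proof}

For later use we note that
\begin{equation}\label{simple}
2\arctan(2\gamma)\leq-\pi+\frac1{|\gamma|}\qquad\text{for }\gamma<0 .
\end{equation}

We now turn Proposition \ref{gap} into a maximum principle. In the next two statements $\Phi(s,t)$ is continuous for $0\leq s\leq\rho$, $0\leq t\leq T$, and smooth for $0<s<\rho$, $0<t<T$.

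\begin{prop}\label{twopoint}
Let $u$ be a solution on $\overline B_{R+\rho}(x_0)\times[0,T]$, let $\kappa\geq0$, and suppose that
\begin{equation}\label{super}
\Phi_t\geq2\arctan(2\Phi_{ss})+2n\kappa .
\end{equation}
On the set where $|x-x_0|\leq R$, $|x-y|\leq\rho$ and $0\leq t\leq T$, define
$$Z(x,y,t)=u(x,t)-u(y,t)-\Phi(|x-y|,t)-\kappa|x-x_0|^2 .$$
If $Z\leq0$ wherever $t=0$, $x=y$, $|x-y|=\rho$ or $|x-x_0|=R$, then $Z\leq0$ everywhere.
\end{prop}

\begin{proof}
If not, then for small $\e>0$ the function $Z-\e/(T-t)$ has a positive maximum at a point $(x,y,t)$ with $0<t<T$, $0<|x-y|<\rho$ and $|x-x_0|<R$. Let $e=(x-y)/|x-y|$, and let $B$ be the Hessian of $h\mapsto\Phi(|h|,t)$ at $h=x-y$. Then $Be=\Phi_{ss}e$.

We apply the parabolic theorem of sums \cite[Theorem 8.3]{CIL} to $u(x,t)-\kappa|x-x_0|^2$ and $-u(y,t)$. Its hypothesis on time derivatives holds because $\Theta$ is bounded. For each $\delta>0$ we obtain numbers $b_1,b_2$ and symmetric matrices $X,Y$ such that
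$$b_1-b_2=\Phi_t+\frac\e{(T-t)^2},\qquad b_1\leq\Theta(X+2\kappa I),\qquad b_2\geq\Theta(Y),$$
and
$$X(\xi)-Y(\eta)\leq(B+2\delta B^2)(\xi-\eta)\qquad\text{for all }\xi,\eta\in\R^n .$$
In particular \eqref{pair} holds with $\gamma=\Phi_{ss}+2\delta\Phi_{ss}^2$. By Lemma \ref{rankone} and Proposition \ref{gap},
$$\Phi_t+\frac\e{T^2}\leq2\arctan\big(2\Phi_{ss}+4\delta\Phi_{ss}^2\big)+2n\kappa .$$
Letting $\delta\to0$ contradicts \eqref{super}.
\end{proof}

\begin{lem}\label{global}
Let $u$ be a solution on $\R^n\times[0,T]$, let $0<\rho\leq\infty$, and suppose that $\Phi_t\geq2\arctan(2\Phi_{ss})$. Assume that
$$u(x,t)-u(y,t)-\Phi(|x-y|,t)$$
is bounded above for $|x-y|\leq\rho$, and is nonpositive wherever $t=0$, $x=y$ or $|x-y|=\rho$. Then it is nonpositive for all $|x-y|\leq\rho$ and $0\leq t\leq T$.
\end{lem}

\begin{proof}
Let $M>0$ be an upper bound, and fix $x_0\in\R^n$ and $\kappa>0$. Apply Proposition \ref{twopoint} to $\Phi+\kappa s+2n\kappa t$ with $R=\sqrt{M/\kappa}$, replacing $\rho$ by $M/\kappa$ if $\rho=\infty$. Evaluate the conclusion at $x=x_0$ and let $\kappa\to0$.
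\end{proof}

\section{Proof of Theorem \ref{main}}

We first prove an interior estimate which uses no information on the lateral boundary.

\begin{prop}\label{interior}
Let $u$ be a solution on $\overline B_{2R}(x_0)\times[0,T]$, and let $0<\rho\leq R$. Suppose that $|u(x,0)-u(y,0)|\leq a$ for all $x,y\in\overline B_{2R}(x_0)$ with $|x-y|\leq\rho$. Put $K=a+n\pi T$ and assume that
$$\delta:=\pi-\frac aT-\frac{2nK}{R^2}>0 .$$
Then
$$|Du|(x_0,T)\leq L:=\frac K\rho+\frac\rho{2\delta}.$$
\end{prop}

\begin{proof}
Let $\kappa=K/R^2$ and
$$\Phi(s,t)=\frac aT(T-t)+Ls-\frac{s^2}{2\delta}.$$
By \eqref{simple},
$$2\arctan(2\Phi_{ss})+2n\kappa\leq-\pi+\delta+2n\kappa=-\frac aT=\Phi_t ,$$
so \eqref{super} holds. For $0\leq s\leq\rho$ we have
$$\Phi(s,t)\geq\frac aT(T-t)+\frac{Ks}\rho .$$
Hence the function $Z$ of Proposition \ref{twopoint} is nonpositive when $t=0$ or $x=y$. By \eqref{time}, $u(x,t)-u(y,t)\leq K$ for $|x-y|\leq\rho$. So $Z\leq0$ also when $|x-y|=\rho$ or $|x-x_0|=R$. Thus $Z\leq0$ everywhere. At $x=x_0$ and $t=T$ this gives $u(x_0,T)-u(y,T)\leq L|x_0-y|$. The same argument applies to $-u$.
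\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (i), apply Proposition \ref{interior} with $T=t$, $a=\pi t/2$ and $R=4n\sqrt t$. Then $K=(n+\frac12)\pi t$ and $2nK/R^2\leq\pi/4$, so $\delta\geq\pi/4$. Since $\rho^2\leq t$,
$$|Du|(x,t)\leq\Big(n+\frac12\Big)\frac{\pi t}\rho+\frac{2\rho}\pi\leq(n+1)\frac{\pi t}\rho .$$

This argument uses the solution only on $\overline B_{8n\sqrt t}(x)\times[0,t]$. Now let $u$ be a solution on any open subset of space-time, and let $E$ be a compact subset. For a small fixed $T$, the cylinders $\overline B_{8n\sqrt T}(x)\times[t-T,t]$ with $(x,t)\in E$ lie in one compact subset of the domain. By uniform continuity a single $\rho$ works for all of them, so $|Du|$ is bounded on $E$. Together with \eqref{time}, this shows that $u$ is locally Lipschitz, as asserted in the theorem and in Remark \ref{r1}.

We turn to (ii). Comparing $u(x+h,t)$ with $u(x,t)+a+\Lambda|h|$ by Theorem \ref{comparison} shows that
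\begin{equation}\label{coarset}
|u(x,t)-u(y,t)|\leq a+\Lambda|x-y|\qquad\text{for all }t\geq0 .
\end{equation}
The same comparison with $a=0$ shows that the Lipschitz constant of $u(\cdot,t)$ does not increase. It therefore suffices to treat $t=t_0+\tau$.

\medskip
{\bf Claim 1:} If \eqref{coarse} holds and $T>t_0$, then
$$|Du|(x,T)\leq\Lambda+\sqrt{\frac{2t_0T}{T-t_0}}\qquad\text{for all }x.$$

Put $\delta=\pi-a/T$, $\rho=\sqrt{2a\delta}$ and $L=\sqrt{2a/\delta}$, and let
$$\Phi(s,t)=\Lambda s+\frac aT(T-t)+Ls-\frac{s^2}{2\delta}.$$
Then $\Phi_t=-\pi+\delta\geq2\arctan(2\Phi_{ss})$ by \eqref{simple}. The function $Ls-s^2/(2\delta)$ is nonnegative on $[0,\rho]$ and equals $a$ at $s=\rho$. So \eqref{coarset} gives the remaining hypotheses of Lemma \ref{global}. At $t=T$ the lemma yields $|Du|\leq\Lambda+L$, which is the claim.

\medskip
{\bf Claim 2:} If \eqref{coarse} holds, then for every $p>0$ and all $x,y$,
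\begin{equation}\label{gauss}
|u(x,t_0)-u(y,t_0)|\leq a\,e^{-p^2/(4t_0)}+(\Lambda+p)|x-y| .
\end{equation}

Put $\lambda=p/(2t_0)$ and $\rho=\lambda a$. For $0\leq s\leq\rho$ and $0\leq t\leq t_0$ let
$$\Phi(s,t)=\Lambda s+a-\pi t+\frac s\lambda\Big(1+\lambda^2t+\log\frac{\lambda a}s\Big),$$
defined by continuity at $s=0$. Then $\Phi_{ss}=-1/(\lambda s)$ and $\Phi_t=-\pi+\lambda s$, so $\Phi_t\geq2\arctan(2\Phi_{ss})$ by \eqref{simple}. Since $a-\pi t\geq0$, we also have
$$\Phi(s,t)\geq\Lambda s,\qquad\Phi(s,0)\geq a+\Lambda s,\qquad\Phi(\rho,t)\geq a+\Lambda\rho .$$
By \eqref{coarset} and Lemma \ref{global}, it follows that $|u(x,t_0)-u(y,t_0)|\leq\Phi(|x-y|,t_0)$ for $|x-y|\leq\rho$.

Next we use $1+\log z\leq z$ with $z=(\lambda a/s)e^{\lambda^2t_0-\lambda p}$. This gives
$$\Phi(s,t_0)\leq(\Lambda+p)s+a\,e^{\lambda^2t_0-\lambda p}=(\Lambda+p)s+a\,e^{-p^2/(4t_0)},$$
and proves \eqref{gauss} for $|x-y|\leq\rho$. For $s=|x-y|>\rho$ the claim follows from \eqref{coarset}, because
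$$a+\Lambda s\leq\Phi(\rho,t_0)+\Lambda(s-\rho)\leq(\Lambda+p)s+a\,e^{-p^2/(4t_0)} .$$

\medskip
Finally take $p=2\sqrt{t_0\log(2t_0/\tau)}$, so that $a\,e^{-p^2/(4t_0)}=\pi\tau/2$. By Claim 2, the function $u(\cdot,t_0)$ satisfies \eqref{coarse} with $(a,\Lambda)$ replaced by $(\pi\tau/2,\Lambda+p)$. The corresponding waiting time is $\tau/2$. Applying Claim 1 from time $t_0$ with $T=\tau$, we obtain
$$|Du|(x,t_0+\tau)\leq\Lambda+p+\sqrt{2\tau},$$
which is (ii).
\end{proof}

\section{Proofs of Theorem \ref{trace} and Theorem \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{trace}]
Let $v$ be a smooth solution of \eqref{csf} on $\R\times(0,T)$. Fix $t_1\in(0,T)$ and define
$$u(x,t)=\int_0^xv(y,t)\,dy+\int_{t_1}^t\arctan v_x(0,s)\,ds .$$
Since \eqref{csf} reads $v_t=(\arctan v_x)_x$, we have $u_x=v$ and $u_t=\arctan u_{xx}$. In particular $|u_t|<\pi/2$. So $u(\cdot,t)$ converges uniformly on $\R$, as $t\to0$, to a continuous function $u_0$, and $v(\cdot,t)\to u_0'$ as distributions. If two solutions have the same limit, then their potentials differ by a constant at $t=0$. By Theorem \ref{comparison} they differ by that constant at all times. This proves (i).

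For (ii), choose $u_0^k\in C_c^\infty(\R)$ converging to $u_0$ locally uniformly. Let $v^k$ be the solution of \eqref{csf} with initial value $(u_0^k)'$ given by Theorem \ref{curves}, and put
$$u^k(x,t)=u_0^k(x)+\int_0^t\arctan v^k_x(x,s)\,ds .$$
Then $u^k_x=v^k$, and $u^k$ solves \eqref{flow} with initial value $u^k_0$.

The functions $u_0^k$ are equicontinuous on compact sets. Theorem \ref{main} (i) therefore bounds $v^k$ on each compact subset of $\R\times(0,\infty)$, uniformly in $k$. By Theorem \ref{curves}, a subsequence of $u^k$ converges smoothly on these subsets to a solution $\tilde u$. It satisfies $|\tilde u(x,t)-u_0(x)|\leq\pi t/2$, so $\tilde u=u$ by Theorem \ref{comparison}. Hence $u$ is smooth for $t>0$, and differentiating \eqref{flow} gives (ii).

If $v\geq0$, then $u_0$ is nondecreasing. Conversely, if $u_0$ is nondecreasing, then comparison of $u$ with its translates gives $v\geq0$. The derivatives of continuous nondecreasing functions are exactly the nonnegative Radon measures without atoms, and the last assertion follows.
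\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We divide the proof into four steps.

\medskip
{\bf Step 1 (modulus of continuity):} The function $\varphi$ is odd in the space variable by uniqueness, and it is smooth for $t>0$ by Theorem \ref{trace}. Thus $\Phi(s,t)=2\varphi(s/2,t)$ satisfies
$$\Phi(0,t)=0,\qquad\Phi_t=2\arctan(2\Phi_{ss}).$$
By \eqref{time} and the hypothesis at $t=0$,
$$u(x,t)-u(y,t)-\Phi(|x-y|,t)\leq(n+1)\pi t .$$
Lemma \ref{global} with $\rho=\infty$ now gives (i).

\medskip
{\bf Step 2 (independence of the dimension):} A solution on $\R$ is also a solution on $\R^n$ depending only on $x_1$, so $L_1\leq L_n$.

For the converse let $\osc u_0\leq a$, and suppose first that $u_0$ is uniformly continuous. Its least modulus of continuity $\omega$ is subadditive, continuous and at most $a$. Let $\varphi_0$ be the odd function equal to $\omega(2s)/2$ for $s\geq0$, and let $\varphi$ be the corresponding solution. Then $\osc\varphi_0\leq a$, and Step 1 gives
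\begin{equation}\label{L1}
|u(x,t)-u(y,t)|\leq2\varphi(|x-y|/2,t)\leq L_1(a,t)\,|x-y| .
\end{equation}

In general, let $u_0^k$ be the composition of $u_0$ with the nearest point projection onto $\overline B_k(0)$, and let $u^k$ be the corresponding solution. Then $u_0^k$ is uniformly continuous, $\osc u_0^k\leq a$, and $|u_0-u_0^k|\leq a|x|^2/k^2$. By Lemma \ref{rankone}, the functions
$$u^k\pm\frac a{k^2}\big(|x|^2+2nt\big)$$
are a supersolution and a subsolution. So $u^k\to u$ locally uniformly by Theorem \ref{comparison}, and the Lipschitz bound in \eqref{L1} passes to the limit. Hence $L_n=L_1$.

\medskip
{\bf Step 3 (a lower barrier):} Fix $0<c<2$. For $0<z\leq z_0\leq e^{-1}$ write $\ell=\log(1/z)$ and $\ell_0=\log(1/z_0)$, and let
$$G(z)=cz\big(\sqrt\ell-\sqrt{\ell_0}\big),\qquad G(0)=0 .$$
Then
$$G-\frac z2G'=cz\Big(\frac{\sqrt\ell-\sqrt{\ell_0}}2+\frac1{4\sqrt\ell}\Big)\leq\frac c2z\sqrt\ell,
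\qquad
G''=-\frac c{2z\sqrt\ell}\Big(1+\frac1{2\ell}\Big).$$
The function $G''$ does not depend on $z_0$, and
$$\lim_{z\to0}\frac{\arctan(1/|G''|)}{z\sqrt\ell}=\frac2c>\frac c2 .$$
We may therefore fix $z_0=z_0(c)$ so small that $g(s,t)=t\,G(s/\sqrt t)$ satisfies
\begin{equation}\label{sub}
g_t<\arctan\frac1{|g_{ss}|}=\frac\pi2+\arctan g_{ss}\qquad\text{for }0<s<z_0\sqrt t .
\end{equation}
Also $g=0$ when $s=0$ or $s=z_0\sqrt t$.

For $\e>0$ let $u^\e$ be the solution on $\R$ with initial value
$$u_0^\e(x)=\frac a2\max\big(-1,\min(1,x/\e)\big).$$
It is odd in $x$ and smooth for $t>0$. For $s\geq0$ define
$$w(s,t)=u^\e(\e+s,t)-\frac a2+\frac{\pi t}2 .$$
Then $w\geq0$ by \eqref{time}, and $w_t=\frac\pi2+\arctan w_{ss}$.

Suppose that $w-g$ had a negative minimum on the compact set $\{0\leq s\leq z_0\sqrt t,\ 0\leq t\leq T\}$. It would be attained where $0<s<z_0\sqrt t$. At that point $w_t\leq g_t$ and $w_{ss}\geq g_{ss}$, contrary to \eqref{sub}. Hence $w\geq g$ on this set, for every $T$.

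\medskip
{\bf Step 4 (conclusion):} Since $\osc u_0^\e=a$ and $u^\e(0,t)=0$, we have
$$L_1(a,t)\geq\frac{u^\e(\e+s,t)}{\e+s}.$$
Using Step 3 and letting $\e\to0$, we find that for $0<s\leq z_0\sqrt t$,
\begin{equation}\label{lower}
L_1(a,t)\geq\frac{a-\pi t}{2s}+c\sqrt t\,\Big(\sqrt{\log(\sqrt t/s)}-\sqrt{\ell_0}\Big).
\end{equation}
If $t\leq t_0$, then letting $s\to0$ gives $L_1(a,t)=\infty$. If $t=t_0+\tau$ with $\tau$ small, then $s=\tau/\sqrt t$ is allowed in \eqref{lower}, and
$$L_1(a,t)\geq\sqrt t\,\Big(c\sqrt{\log(t/\tau)}-c\sqrt{\ell_0}-\frac\pi2\Big).$$
As $c<2$ was arbitrary, the lower limit of the quotient in (ii) is at least $2$. On the other hand, Theorem \ref{main} (ii) with $\Lambda=0$ shows that $L_n(a,t)<\infty$ for every $t>t_0$, and that the upper limit is at most $2$.
\end{proof}

\end{document}
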